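\documentclass[leqno,12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumption}[theorem]{Assumptions}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\KK}{{\mathbb K}}
\newcommand{\kk}{\Bbbk}
\newcommand{\V}{{\mathbb V}}
\newcommand{\BBB}{{\mathcal B}}
\newcommand{\CCC}{{\mathcal C}}
\newcommand{\HHH}{{\mathcal H}}
\newcommand{\MMM}{{\mathcal M}}
\newcommand{\OOO}{{\mathcal O}}
\newcommand{\alie}{{\mathfrak a}}
\newcommand{\hlie}{{\mathfrak h}}
\newcommand{\plie}{{\mathfrak p}}
\newcommand{\zlie}{{\mathfrak z}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\dbar}{\overline{\partial}}
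\newcommand{\Xo}{X^{\circ}}
\newcommand{\loc}{{\mathrm{loc}}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ad}{ad}

\title[Principal pairs at infinite coupling]
{Hitchin--Kobayashi correspondences for principal pairs at infinite coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A polystable principal pair with linear fibre admits a solution of the vortex
equations for every value of the coupling constant. We study the limit of these
solutions as the coupling constant tends to infinity. The base is a compact
Kaehler manifold of any dimension, the reductive group and its representation
are arbitrary, and the general value of the section is assumed to have a closed
orbit. The limit is governed by the Hermitian--Einstein equation relative to the
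stabilizer of the section, with parabolic weights given by a path of least
energy in a Bruhat--Tits building. If the identity component of the stabilizer
is a torus, we prove that the whole family converges up to gauge outside an
analytic set, and we compute its limit. For an arbitrary stabilizer we prove a
Hitchin--Kobayashi correspondence: the family converges to an irreducible
solution of the limiting problem if and only if an algebraic stability condition
holds. The examples include Higgs bundles of any rank in any dimension,
Vafa--Witten pairs and quiver bundles.
\end{abstract}
\maketitle

\section{Introduction}

The Hitchin--Kobayashi correspondence attaches to a stable holomorphic object a
solution of a gauge theoretic equation. In the framework of principal pairs,
developed by Banfield \cite{Ba}, Mundet i Riera \cite{M} and Bradlow,
Garc\'{\i}a-Prada and Mundet i Riera \cite{BGM}, the object is a principal
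bundle $P$ with a section $\Phi$ of an associated bundle, and a single theorem
covers vortices, quiver bundles and Higgs bundles. That theorem produces the
solution but does not describe it. A description is needed most near the ends of
the moduli space, which for a linear fibre are approached by multiplying $\Phi$
by a large coupling constant $t$. Stability does not depend on $t$. Each stable
pair therefore has a family of solutions $h_t$, and one would like to know
whether this family converges, and to what.

So far the question has been studied one equation at a time, and mostly on
Riemann surfaces. For Higgs bundles, Mazzeo, Swoboda, Weiss and Witt \cite{MSWW}
found the limit in rank two when the spectral curve is smooth, and higher rank
cases were treated by Collier and Li \cite{CL} and by Fredrickson \cite{F}.
Mochizuki \cite{Mo} settled rank two for all reduced spectral curves. He
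discovered that the limit has parabolic weights which depend on global data. In
higher rank, Mochizuki and Szab\'o \cite[Q1]{MS} asked whether the limit is
independent of the choice of a subsequence, and proved this for locally
irreducible spectral curves. Sagman and Smillie \cite{SS} obtained convergent
subsequences for all Higgs bundles on a Riemann surface. For related limits of
vortices see \cite{GS,Do}. In higher dimension, He \cite{He} showed that for
Higgs fields with generically distinct eigenvalues a subsequence converges
outside the discriminant and a possible bubbling set, and Chen \cite{C} proved
compactness results for the Vafa--Witten equations. These results do not say
which limit occurs.

In this paper we treat the problem for principal pairs, with any reductive
group, any representation and a base of any dimension. We assume that the
general value of $\Phi$ has a closed orbit, with stabilizer $H$, and we let $Z$
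be the analytic set on which $\Phi$ degenerates. As $t\to\infty$ the vortex
equation forces the moment map of $\Phi$ to vanish. What remains of it is the
projection onto the Lie algebra of the stabilizer of $\Phi$ in the gauge group.
Thus the relative equations of \cite{BGM} appear as limits of the absolute ones.
They have many solutions on the complement of $Z$, distinguished by their
parabolic weights, and the problem is to find the weights which the family $h_t$
selects.

Our main result (Theorem \ref{thm:main} in Section \ref{sect:main}) has two
parts. If the identity component of $H$ is a torus, then the family always
converges up to gauge, smoothly outside $Z$, and the weights are the solution of
an explicit finite dimensional problem. This gives a positive answer to the
question of Mochizuki and Szab\'o, for all reductive groups and in all
dimensions. For arbitrary $H$ we define a notion of stability at infinite
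coupling. We prove that it is equivalent both to the existence of an irreducible
solution of the relative equation with certain canonical weights, and to the
convergence of $h_t$ to that solution. We do not treat sections whose general
orbit is not closed, and when the identity component of $H$ is not abelian we do
not determine the limit if the stability condition fails.

The weights arise as follows. Near a general point of a divisor $\{z=0\}$ in
$Z$, repeated use of Luna's slice theorem, as in Kirwan's partial
desingularization \cite{K}, splits $\Phi$ into terms of orders
$z^{e_1},\dots,z^{e_m}$. The $j$-th term begins to constrain the metric at the
radius $t^{-1/(e_j+1)}$. On a logarithmic scale the metric then traces a polygon
in a Bruhat--Tits building, with one vertex for each of these radii, and this
polygon has least energy subject to the constraints. We describe it in Section
\ref{sect:weights}. As in \cite{MSWW,Mo} we compare $h_t$ with an approximate
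solution, but we only need an accuracy of $o(\log t)$, and only at almost every
point of the divisor. Potential theory takes care of the singularities of $Z$,
about which we assume nothing. Section \ref{sect:examples} contains examples,
and the finite dimensional lemmas are proved in the Appendix.

\section{Principal pairs and their stabilizers}

\subsection{Geometric setting}
Let $(X,\omega)$ be a compact connected Kaehler manifold. We put
$\Delta=2\sqrt{-1}\Lambda\partial\dbar$, so that subharmonic functions have
$\Delta f\ge0$. Degrees are normalized as in \cite{BGM}, so a divisor $D$ has
$\deg D=2\pi\Vol(D)$.

Let $G\subset\GL(N,\CC)$ be a connected reductive group, stable under
$g\mapsto g^*$. Let $K$ be its unitary subgroup and $\plie$ the Hermitian part
of its Lie algebra, and put $\la\xi,\eta\ra=\Tr(\xi\eta)$. Let $P$ be a
holomorphic principal $G$-bundle and $E=P\times_G\CC^N$. Given representations
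$\V_i$ of $G$, unitary for $K$, and fixed Hermitian holomorphic bundles $T_i$,
let
$$V=\bigoplus_i(P\times_G\V_i)\otimes T_i,\qquad\Phi\in H^0(X,V).$$
We call $(P,\Phi)$ a {\bf principal pair}. The $T_i$ are fixed twisting bundles,
as in \cite[\S7]{BGM}.

A {\bf metric} is a reduction of $P$ to $K$. In local trivializations $V$ has a
fixed fibre $\V$, with a $K$-invariant norm $|\cdot|_x$ which depends smoothly
on $x$. A metric is then a matrix $h=h(g):=g^*g$ with $g\in G$, and
$|y|_h=|gy|_x$. The metrics at a point form a symmetric space of nonpositive
curvature. Two of them are related by $h=ke^{2\xi}$, where $\xi\in\ad P$ is
Hermitian for both, and their distance is $d(h,k)=|\xi|$.

\subsection{Moment map equations}
Write $\kappa_h=\sqrt{-1}\Lambda F_h$, and define the moment map $\mu_h(y)$ by
$\la\mu_h(y),\xi\ra=\la\xi y,y\ra_h$. It is the gradient of the convex function
$h\mapsto\frac12|y|^2_h$. For a central element $c\in\plie$, the vortex equation
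of $(P,t\Phi)$ is
\begin{equation}\label{eq:vortex}
\kappa_h+t^2\mu_h(\Phi)=c .
\end{equation}

\begin{assumption}\label{ass}\hfil
\begin{enumerate}
\item Equation \eqref{eq:vortex} has a solution $h_t$ for every $t\ge1$.
\item The orbit of $\Phi(x)$ is closed for all $x$ in some nonempty open set.
\end{enumerate}
\end{assumption}

By the Hitchin--Kobayashi correspondence \cite{BGM,LT}, the first assumption is
the polystability of the pair, a condition which does not involve $t$.

\subsection{The stabilizer subgroup and its equation}\label{ss:stab}
By \cite{L}, the vectors with closed orbit fall into finitely many smooth
locally closed subvarieties of $\V$, according to the conjugacy class of their
stabilizer. For one of these, say $\Sigma$, with stabilizer $H$, the set
$\Xo=\Phi^{-1}(\Sigma)$ is the complement of a proper analytic subset $Z$. The
equations of $\overline\Sigma\setminus\Sigma$, evaluated on $\Phi$, form a
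holomorphic section of a vector bundle. Let $\rho\le e^{-1}$ be its norm for some
smooth metric, and put $\ell=-\log\rho$. Then $Z=\{\rho=0\}$, and $-\ell$ is
quasi-plurisubharmonic. We also fix a closed ball $\Omega\subset\Xo$.

The stabilizers $H_x$ of $\Phi(x)$ form a bundle of reductive groups over $\Xo$,
with Lie algebra bundle $\hlie$. Its sections form a subgroup $\HHH$ of the
complex gauge group of $P|_{\Xo}$. By \cite{KN}, the set
$\MMM_x=\{h\mid\mu_h(\Phi(x))=0\}$ consists of the minima of $|\Phi(x)|_h$. It
is totally geodesic, and it is an orbit of the identity component $H_x^\circ$.
We denote by $\bar h$ the point of $\MMM_x$ nearest to $h$, and put
$$\delta(h)=d(h,\bar h),\qquad W(h)=|\Phi|_h^2-|\Phi|^2_{\bar h}.$$
The {\bf relative equation} for a metric $k$ on $\Xo$ is
\begin{equation}\label{eq:relative}
\mu_k(\Phi)=0,\qquad\pi_\hlie(\kappa_k-c)=0,
\end{equation}
where $\pi_\hlie$ is the orthogonal projection (compare \cite[\S3.2]{BGM}).

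Near a point of $\Xo$ we can trivialize $P$ so that $H_x$ is a fixed $*$-stable
group $H$. The point of $\MMM_x$ nearest to the identity is fixed by $K\cap H$.
It is therefore $h(g(x))$, where $g$ is smooth and commutes with $H$. The
sections of $\MMM$ are the metrics $h(ga)$ with $a$ taking values in $H^\circ$,
and
\begin{equation}\label{eq:split}
\kappa_{h(ga)}=\kappa_{h(g)}+\kappa_{h(a)} .
\end{equation}
In particular the norm $|\kappa^\perp|$ of the component of $\kappa_k$
orthogonal to $\hlie$ is the same for all sections $k$ of $\MMM$.

If $H^\circ$ is a torus, its real cocharacters form a flat Euclidean bundle
$\alie\subset\hlie$ with finite monodromy, and $\MMM_x$ is an affine space over
$\alie_x$. We then write $k'-k=\xi$ if $k'=ke^{2\xi}$, and we denote by
$\alie_X$ the space of parallel sections of $\alie$. For $v\in\alie_X$, the gauge
transformation $e^v$ is an automorphism of $(P,\Phi)|_{\Xo}$.

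\subsection{Flags and maximal weights}
An {\bf $\HHH$-flag} $\zeta$ is a filtration
$0=E_0\subset E_1\subset\dots\subset E_r=E$ by saturated subsheaves, with real
weights $\alpha_1>\dots>\alpha_r$, which at the general point $x$ is the
filtration by sums of eigenspaces of a semisimple element of $\hlie_x$ with
these eigenvalues. Put $\alpha_{r+1}=0$. Let $\pi_i$ be the $h$-orthogonal
projection onto $E_i$ and $\zeta^h=\sum(\alpha_i-\alpha_{i+1})\pi_i$, and define
\begin{align*}
\beta_\zeta(h,k)&=\sum_i(\alpha_i-\alpha_{i+1})
 \log\frac{|\det E_i|_h}{|\det E_i|_k},\\
m_\zeta(h)&=\la c-\kappa_h,\zeta^h\ra
 +\sum_{i<r}(\alpha_i-\alpha_{i+1})|\dbar\pi_i|_h^2 .
\end{align*}
The first is a Busemann function of $h$, with gradient $\zeta^h$. The
Chern--Weil formula gives
\begin{equation}\label{eq:CW}
\Delta\beta_\zeta(h,k)=m_\zeta(h)-m_\zeta(k)
\end{equation}
where the $E_i$ are subbundles. Since $\Phi$ is killed by an element which
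defines the same filtration of $V$ as $\zeta^h$, it is a sum of eigenvectors of
$\zeta^h$ with nonnegative eigenvalues. So $\la\mu_h(\Phi),\zeta^h\ra\ge0$, and
\begin{equation}\label{eq:mpos}
m_\zeta(h_t)\ge\sum_{i<r}(\alpha_i-\alpha_{i+1})|\dbar\pi_i|^2_{h_t}\ge0 .
\end{equation}
If $k$ solves \eqref{eq:relative}, then $\zeta^k$ lies in $\hlie$. Hence
$m_\zeta(k)\ge0$, with equality exactly when $\zeta^k$ is parallel. For a flag
defined on all of $X$, the maximal weight of \cite{BGM} is
$$\lambda(\zeta)=\int_Xm_\zeta(h_1)
=\la c,\zeta\ra\Vol(X)-\sum_i\alpha_i\deg(E_i/E_{i-1}).$$

Let $\zlie\subset\plie$ be the space of central elements which kill $\Phi$. For
$\zeta\in\zlie$ the function $\beta_\zeta(h_t,h_1)$ is harmonic on $X$, hence
constant. We normalize $h_t$ by an element of $\exp\zlie$ so that it is zero.

\section{Weights along a divisor}\label{sect:weights}

\subsection{Normal forms}
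From now on $D$ denotes an irreducible component of $Z$ of codimension one. A
{\bf patch} is a small polydisc with coordinates $(z,w)$, centred on $D$, in
which $Z=\{z=0\}$ and over which $P$ and the $T_i$ are trivialized. The function
$\tau=-\log|z|$ is harmonic off $D$, and comparable to $\ell$.

Let $\kk$ be an algebraic closure of the field of meromorphic functions of $w$.
Let $\OOO$ be the ring of power series in some root $z^{1/q}$, with coefficients
in a finite extension of that field, which converge near $(0,w)$ for all $w$
outside a proper analytic subset. It is a henselian valuation ring with residue
field $\kk$, and its fraction field $\KK$ is algebraically closed. Given
finitely many elements of $\KK$, a {\bf general point} is a point of $D$ outside
a suitable proper analytic subset. Near it these elements are holomorphic in
$(z^{1/q},w)$ up to powers of $z$, and any given constructible condition on
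their coefficients which holds over $\kk$ holds there too. We choose a branch
and work on the $q$-fold cover.

\begin{lemma}\label{lem:normal}
There are $*$-stable groups $G=H_0\supsetneq H_1\supsetneq\dots\supsetneq H_m$,
subspaces $\V\supset N_0\supset\dots\supset N_m$, rational numbers
$0\le e_1<\dots<e_m$ and a trivialization of $P$ over $\KK$ in which
$$\Phi=\varphi_0+\sum_{j=1}^mz^{e_j}\varphi_j,\qquad
\varphi_0\in\V^G(\OOO),\quad\varphi_j\in N_{j-1}^{H_j}(\OOO).$$
Here $N_j$ is an $H_j$-module without nonzero invariants. The residue
$\bar\varphi_j$ has a closed $H_{j-1}$-orbit with stabilizer $H_j$, and
$N_j\cap\hlie_{j-1}\bar\varphi_j=0$. The stabilizer of $\Phi$ is $H_m$.
\end{lemma}

We write $\Phi_j=\sum_{i>j}z^{e_i}\varphi_i\in N_j(\KK)$ for the remainders.

\begin{proof}
Split $\V=\V^G\oplus N_0$. Suppose that we have reached a nonzero
$\Phi_j\in N_j(\KK)$ with closed $H_j$-orbit. Let $e_{j+1}$ be the minimum of
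$\ord p(\Phi_j)/\deg p$ over the nonconstant homogeneous invariants $p$. By
semistable reduction \cite[Lemma 5.3]{Mu}, an element of $H_j(\KK)$ makes
$z^{-e_{j+1}}\Phi_j$ integral with residue outside the null cone. A one
parameter subgroup degenerates this residue to a vector $\bar\varphi_{j+1}\ne0$
with closed orbit. Applying its value at $z^\eps$, for small rational $\eps>0$,
makes $\bar\varphi_{j+1}$ the residue.

There are finitely many orbit types, so after conjugation the stabilizer
$H_{j+1}$ is defined over $\CC$ and $*$-stable. Choose an $H_{j+1}$-invariant
complement $N\subset N_j$ of $\hlie_j\bar\varphi_{j+1}$, defined over $\CC$. By
Hensel's lemma an element of $H_j(\OOO)$ moves $z^{-e_{j+1}}\Phi_j$ into
$\bar\varphi_{j+1}+N$. The splitting $N=N^{H_{j+1}}\oplus N_{j+1}$ defines
$\varphi_{j+1}$ and $\Phi_{j+1}$. The latter has order greater than $e_{j+1}$,
and by the slice theorem \cite{L} it has a closed $H_{j+1}$-orbit and the same
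stabilizer as $\Phi_j$. The groups decrease strictly, so the process stops.
\end{proof}

\subsection{A variational problem in the building}
We work in the trivialization of Lemma \ref{lem:normal}. Let $\BBB$ be the
extended Bruhat--Tits building of $G$ over $\KK$. Its points $[z^{-\nu}\gamma]$,
with $\gamma\in G(\KK)$ and $\nu\in\plie$, are the norms
$y\mapsto\exp(-\ord(z^{-\nu}\gamma y))$ on $\KK^N$. The points $[\gamma]$ are
called rational. A point $b$ defines an order function $\ord_b$ on every
representation, and we define $\beta_\zeta(b,b')$ by the same formula as for
metrics. The {\bf model metric} of $[z^{-\nu}\gamma]$ is
$h(e^{\tau\nu}\gamma)$. Near a general point it is well defined up to bounded
distance, and the model metrics $k,k'$ of $b,b'$ satisfy
$\beta_\zeta(k,k')=\beta_\zeta(b,b')\tau+O(1)$.

The holomorphic structure of $P$ along $D$ defines a point
$b_D=[\gamma_0]$, which has $h_1$ as a model metric. Let $\BBB_j\subset\BBB$ be
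the building of $H_j^\circ$. Put $s_0=0$ and $b_0=b_D$, and for $1\le j\le m$
put
$$s_j=e_j+1,\qquad\CCC_j=\{b\in\BBB_j\mid\ord_b\Phi_j\ge e_j\}.$$
These sets are closed, convex and nonempty. If $H^\circ$ is a torus, then
$\CCC_m=\BBB_m$ is the vector space $\plie\cap\hlie_m$, which is the fibre of
$\alie$, and we let $v$ be any element of it. Otherwise we take $v=0$. Consider
on $\CCC_1\times\dots\times\CCC_m$ the function
\begin{equation}\label{eq:J}
J_v(b_1,\dots,b_m)=\sum_{j=1}^m\frac{d(b_{j-1},b_j)^2}{2(s_j-s_{j-1})}
-\la v,b_m\ra .
\end{equation}

\begin{lemma}\label{lem:polygon}
The function $J_v$ has a unique minimizer, whose entries are rational if $v$ is
rational. Let $b_m$ be its last entry and put
$$a_D(v)=b_m-s_mv\in\BBB_m .$$
\begin{enumerate}
\item $\la a_D(v)-a_D(v'),v-v'\ra\le-|a_D(v)-a_D(v')|^2/s_m$. In particular
$a_D$ is Lipschitz.
\item If $H^\circ$ is a torus and $\zeta\in\BBB_m$ is a unit vector, then
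$\inf_{R>0}\beta_{-\zeta}(b_D,a_D(R\zeta))\le0$.
\item Up to bounded distance near general points, the model metric of $a_D(v)$
depends neither on the patch nor on the normal form.
\end{enumerate}
\end{lemma}

\begin{proof}
If we allow only one root $z^{1/q}$, the building is a complete CAT(0) space.
Join two tuples by geodesics, of lengths $d_j$, with $d_0=0$. By the
quadrilateral comparison inequality \cite[Corollary 2.1.3]{KS}, the second
derivative of $J_v$ along this path is at least
$\sum(d_j-d_{j-1})^2/(s_j-s_{j-1})\ge\max_jd_j^2/s_m$. So there is a unique
minimizer. It does not change when $q$ is replaced by a multiple, because it is
Galois invariant and the fixed points of a tame Galois group form the building
of the smaller field \cite{P}. For each $j$ fix an apartment of $\BBB_{j-1}$
containing $b_{j-1}$ and $b_j$. Among tuples lying in these apartments we are
minimizing a strictly convex quadratic function on a rational polyhedron. This
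proves rationality.

The same convexity gives $J_v(b')\ge J_v(b)+|b_m-b_m'|^2/2s_m$ for the
minimizers $b$ of $J_v$ and $b'$ of $J_{v'}$. Adding the symmetric inequality we
get $\la b_m-b_m',v-v'\ra\ge|b_m-b_m'|^2/s_m$, which is (1).

For (2), put $Q(R)=-\min J_{R\zeta}+R\beta_{-\zeta}(b_0,0)-s_mR^2/2$. The sum in
\eqref{eq:J} is at least $d(b_0,b_m)^2/2s_m$, and
$\la\zeta,b_m\ra+\beta_{-\zeta}(b_0,0)=\beta_{-\zeta}(b_0,b_m)\le d(b_0,b_m)$.
Hence $Q\le0$, and so $\inf Q'\le0$. But
$Q'(R)=\beta_{-\zeta}(b_0,a_D(R\zeta))$.

Part (3) is proved at the end of the Appendix.
\end{proof}

By (3), numbers such as $\beta_\zeta(b_D,a_D(v))$ depend only on $D$, for
$v\in\alie_X$ or $v=0$.

\subsection{Limiting configurations and definition of stability}

\begin{definition}
A {\bf limiting configuration} with weights $a_D(v)$ is a smooth solution $k$ of
\eqref{eq:relative} on $\Xo$, with $d(k,h_1)\le C\ell$, which near the general
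point of each patch is at bounded distance from the model metric of $a_D(v)$. It
is {\bf irreducible} if every parallel Hermitian section of $\hlie$ lies in
$\zlie$.
\end{definition}

\begin{definition}
For an $\HHH$-flag $\zeta$ on $X$ put
$$\lambda_\infty(\zeta;v)=\lambda(\zeta)-\sum_D\beta_\zeta(b_D,a_D(v))\deg D .$$
The pair is {\bf stable at infinite coupling} if $\lambda_\infty(\zeta;0)>0$ for
every $\HHH$-flag $\zeta$ which does not come from $\zlie$.
\end{definition}

Thus $\lambda_\infty$ is obtained from $\lambda$ on replacing degrees by
parabolic degrees.

\section{The Main Theorem}\label{sect:main}

\begin{theorem}[{\bf Main Theorem}]\label{thm:main}
Let $(P,\Phi)$ satisfy Assumptions \ref{ass}.
\begin{enumerate}
\item Suppose that $H^\circ$ is a torus. Then every $\zeta\in\alie_X$ defines an
$\HHH$-flag on $X$, and the equations
\begin{equation}\label{eq:balance}
\lambda_\infty(\zeta;v)=0\qquad\text{for all }\zeta\in\alie_X
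\end{equation}
have a solution $v\in\alie_X$. All solutions give the same weights $a_D(v)$.
There is a limiting configuration $h_\infty$ with these weights, unique up to
$\exp\alie_X$, and there are $v_t\in\alie_X$ such that
$$(e^{-v_t})^*h_t\longrightarrow h_\infty\quad\text{in }C^\infty_\loc(\Xo)
\text{ as }t\to\infty .$$
\item For arbitrary $H$ the following are equivalent:
\begin{enumerate}
\item the pair is stable at infinite coupling;
\item there is an irreducible limiting configuration with weights $a_D(0)$;
\item as $t\to\infty$, the metrics $h_t$ converge in $C^\infty_\loc(\Xo)$ to such
a configuration.
\end{enumerate}
\end{enumerate}
\end{theorem}

Throughout the proof, constants do not depend on $t$ unless we say so.

\subsection{Preliminaries}
For two metrics $h=ke^{2\xi}$ we have the standard identity (see
\cite{UY,S,LT})
\begin{equation}\label{eq:bochner}
\tfrac12\Delta|\xi|^2=\la\kappa_k-\kappa_h,\xi\ra
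+\la\Psi(\xi)\dbar\xi,\dbar\xi\ra_k .
\end{equation}
Here $\Psi(\xi)$ is the function $(e^{2x}-1)/x$ applied to $\ad\xi$. The last
term is at least $|\nabla|\xi||^2$, and it vanishes only where $\xi$ is
parallel. Convexity of $W$ gives $2\la\mu_h(\Phi),\xi\ra\ge W(h)-W(k)$. So for
$h=h_t$ the distance $f=d(h_t,k)$ satisfies, where it is positive,
\begin{equation}\label{eq:dist}
\Delta f\ge\la\kappa_k-c,\xi/f\ra+t^2\,\frac{W(h_t)-W(k)}{2f}.
\end{equation}

We say that a function $f$ has {\bf slope at most $\sigma$} along $D$ if, for
every $\eps>0$, almost every point of $D$ has a neighbourhood on which
$f-(\sigma+\eps)\tau$ is bounded above.

\begin{lemma}\label{lem:potential}
Let $f$ be a quasi-subharmonic function on $\Xo$ with $\Delta f\ge-A$, such that
$f-A\ell$ is bounded above.
\begin{enumerate}
\item $f\le\sup_\Omega f+CA\ell$, where $C$ does not depend on $f$.
\item If $f$ has slope at most $\sigma_D$ along $D$, then $f-\sigma_D\tau$ is
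locally bounded above in each patch. This statement is local. If the hypothesis
holds for all $D$, then
$$\int_{\Xo}\Delta f\le\sum_D\sigma_D\deg D .$$
If moreover $f$ is subharmonic and all $\sigma_D\le0$, then $f$ is constant and
all $\sigma_D=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The set $Z$ is polar, so $f-A\ell$ extends to $X$ with
$\Delta(f-A\ell)\ge-CA$. For such a function
$\sup_X\le\sup_\Omega+CA$, by $L^1$ compactness. This is (1).

It also follows that $\Delta f$ is a measure on $X$, whose restriction to $Z$ is
bounded below by that of $A\Delta\ell$. By the support theorem for closed
currents, the latter is a linear combination of the area measures $[D]$. Apply
the same extension to $f-(\sigma_D+\eps)\tau$, and recall that
$\Delta\tau=-2\pi[D]$. We get $\Delta f|_Z\ge-2\pi(\sigma_D+\eps)[D]$ on an open
subset of $D$ of full area. Hence $\Delta f|_Z\ge-2\pi\sum\sigma_D[D]$
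everywhere. All of (2) follows, since $\Delta f$ has total mass zero on $X$.
\end{proof}

\begin{lemma}\label{lem:neck}
Let $f_t$ be functions on the part $\tau\le T_t$ of a neighbourhood of a point
of $D$ in a patch, or of its $q$-fold cover. Suppose that
$\Delta f_t\ge-C|z|^{1/q-2}$, that $f_t\le C\tau$, and that $f_t\le\eps T_t$
where $\tau=T_t$. Then $f_t\le2\eps\tau+C'$ on a smaller neighbourhood,
independent of $t$.
\end{lemma}

\begin{proof}
Centre the coordinates at the point. We have $\Delta(|w|^2\tau)=O(|z|^{-1})$.
The maximum principle on a fixed polydisc therefore bounds $f_t$ by
$(\eps+C_1|w|^2)\tau+C_3-C_2|z|^{1/2q}$, for constants $C_1,C_2,C_3$ chosen in
this order.
\end{proof}

\begin{lemma}\label{lem:degree}\hfil
\begin{enumerate}
\item Let $\zeta$ be an $\HHH$-flag on $\Xo$, and let $f\le C\ell$ be
subharmonic with $\Delta f\ge m_\zeta(h_1)$. Then $\zeta$ extends to $X$. If $f$
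has slopes at most $\sigma_D$, then $\lambda(\zeta)\le\sum\sigma_D\deg D$.
\item Let $k$ be a limiting configuration with weights $a_D(v)$. Then
$\int_{\Xo}m_\zeta(k)\le\lambda_\infty(\zeta;v)$ for every $\HHH$-flag on $X$.
Every parallel Hermitian section $\zeta$ of $\hlie$ defines such a flag, and
$\lambda_\infty(\zeta;v)=0$.
\item If $k$ and $ke^{2\xi}$ are limiting configurations with the same weights,
then $\xi$ is a parallel section of $\hlie$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Lemma \ref{lem:potential}, $m_\zeta(h_1)$ is integrable. By
\eqref{eq:mpos} the bounded projections $\pi_i$ then lie in $L^2_1(X)$. They are
weakly holomorphic subbundles, so they define coherent subsheaves on $X$
\cite{UY}. The inequality is Lemma \ref{lem:potential}(2).

(2) Choose smooth metrics on the line bundles $\det E_i$, and let $f$ be the sum
of $(\alpha_i-\alpha_{i+1})\log|\det E_i|_k$, the norms being taken relative to
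these metrics. Then $f\le C\ell$, and $f$ has slopes
$-\beta_\zeta(b_D,a_D(v))$. Moreover $\Delta f$ is $m_\zeta(k)$ minus a smooth
function with integral $\lambda(\zeta)$. Lemma \ref{lem:potential}(2) gives the
inequality. If $\zeta$ is parallel, then (1) applies to $\beta_\zeta(h_1,k)$ and
gives $\lambda_\infty(\zeta;v)\le0$.

(3) The section $\xi$ lies in $\hlie$, so the first term on the right of
\eqref{eq:bochner} vanishes. Thus $|\xi|$ is subharmonic with slopes zero. It is
therefore constant, and $\xi$ is parallel.
\end{proof}

\subsection{Estimates away from $Z$}
The next result is a version, for an arbitrary representation, of the asymptotic
decoupling proved for Higgs bundles in \cite{Mo}.

\begin{prop}\label{prop:away}\hfil
\begin{enumerate}
\item On $\Xo$ we have $\delta(h_t)\le C\ell$ and
$\delta(h_t)\le Ct^{-2}\rho^{-M}$, for some $M$.
\item Let $h_t'$ be pull-backs of $h_t$ by automorphisms of $(P,\Phi)|_{\Xo}$,
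locally bounded along a sequence $t\to\infty$. Then a subsequence converges in
$C^\infty_\loc(\Xo)$ to a solution of \eqref{eq:relative}.
\item If $d(h_t,h_1)\le R_t+C\ell$ on $\Xo$, then
$d(h_t,h_1)\le R_t+C'\log2t$ on $X$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) The Bochner formula gives
$\frac12\Delta|\Phi|^2\ge t^2|\mu(\Phi)|^2-C|\Phi|^2$ for the metric $h_t$. The
only zero of $\mu$ in the null cone is the origin. By homogeneity
$|y|^2\le C(|\mu(y)|+\sum|p(y)|^{2/\deg p})$, where $p$ runs through homogeneous
generators of the invariants. At a maximum of $|\Phi|$ these two inequalities
give $|\Phi|_{h_t}\le C_0$.

For $k\in\MMM_x$, let $s$ be the minimum of $|\xi\Phi|_k$ over unit Hermitian
$\xi\perp\hlie_x$. Let $h=\bar he^{2\xi}$, and decompose
$\Phi=\sum\Phi_\alpha$ into eigenvectors of $\xi$. For the metric $\bar h$ we
have $\sum\alpha|\Phi_\alpha|^2=0$ and
$\sum\alpha^2|\Phi_\alpha|^2\ge s^2|\xi|^2$. Hence
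$\sum_{\alpha>0}\alpha|\Phi_\alpha|^2\ge s^2|\xi|/C$, and by Cauchy--Schwarz
$$W(h)\ge2\sum_{\alpha>0}\alpha^2|\Phi_\alpha|^2\ge s^4\delta(h)^2/C .$$
Consider the quantities $1/s$, $|\kappa^\perp|$ and
$$\sup_{|\Phi|_h\le C_0}\ \min_{k\in\MMM_x}\Tr(k^{-1}h+h^{-1}k).$$
They are semialgebraic functions of the $2$-jets of $\Phi$, of $|\cdot|_x$ and
of $\omega$. They are locally bounded as long as $\Phi$ takes values in
$\Sigma$, the third because of the inequality just proved. By the
{\L}ojasiewicz inequality they are bounded by a power of $1/\rho$. The bound for
the third gives $\delta(h_t)\le C\ell$.

Now take $k=\bar h_t$ in \eqref{eq:dist}. Then $\xi\perp\hlie$, so
$\delta=\delta(h_t)$ satisfies
\begin{equation}\label{eq:delta}
\Delta\delta\ge\frac{t^2W(h_t)}{2\delta}-|\kappa^\perp|-|c|
\ge C^{-1}t^2\rho^{M}\delta-C\rho^{-M}.
\end{equation}
On the ball about $x$ of radius $r=\rho(x)/C$, compare $\delta$ with the
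function $A+C\ell(x)|y-x|^2/r^2$ of $y$. This is a supersolution if
$A=Ct^{-2}\rho(x)^{-M'}$ with $M'$ large, which proves the second bound.

(2) By (1), $t^2\mu$ and hence $\kappa_{h_t'}$ are locally bounded. Bounds on a
metric, its inverse and its mean curvature give interior $L^p_2$ bounds for all
$p$ (\cite[Proposition 1]{BS}, \cite[Theorem C.1]{JW}). In the local
trivialization of \S\ref{ss:stab} write $h_t'=h(e^\xi ge^\eta)$, with
$\eta\in\plie\cap\hlie$ and $\xi\in\plie$ orthogonal to $\hlie$. The equation
for $y=(\eta,\xi)$ reads
$$\Delta y=N(x,y,\nabla y)+t^2(0,Q(x)\xi)+t^2B(x,y)(\xi,\xi),$$
with $N,B,Q$ smooth and $Q$ symmetric and positive definite. We have bounds for
$y$ in $C^1$ and for $t^2\xi$ in $C^0$. If $y$ is bounded in $L^2_{l+1}$, then
Moser's product estimates bound the first and third terms in $L^2_l$. The
interior estimates for $\Delta$ and for $t^2Q-\Delta$, which are uniform in $t$,
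then bound $y$ in $L^2_{l+2}$. So a subsequence converges smoothly. Its limit
lies in $\MMM$ by (1). It solves \eqref{eq:relative} because
$\la\mu_h(\Phi),\zeta\ra=0$ for all $h$ and all $\zeta\in\hlie$.

(3) By \eqref{eq:dist}, $\Delta\max(d(h_t,h_1),1)\ge-Ct^2$. If $A$ is large, the
tube $\{\rho<t^{-A}\}$ has such small volume that $t^2$ times its characteristic
function has bounded Green potential. Apply the maximum principle on this tube.
\end{proof}

\subsection{Estimates near a divisor}
Let $v$ be rational, and let $b_j=[\gamma_j]$, with
$\gamma_j\in H_j^\circ(\KK)$, be the minimizer of $J_v$. Let $x_0$ be a general
point, and let $g_j$ be the functions of Lemma \ref{lem:zeros}. Put
$$k^v=h(g_me^{-s_m\tau v}\gamma_m),\qquad L=\log(t\log t).$$
The metric $k^v$ is a section of $\MMM$ at bounded distance from the model
metric of $a_D(v)$, and $|\kappa_{k^v}|\le C|z|^{1/q-2}$.

\begin{prop}\label{prop:near}
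Suppose that for some numbers $R_t\ge0$ we have
$d(h_t,k^ve^{2Lv})\le R_t+C\tau$ near $x_0$, and $d(h_t,h_1)\le R_t+CL$ on $X$.
Then for every $\eps>0$ there is a neighbourhood of $x_0$ in which, for all
large $t$,
$$d(h_t,k^ve^{2Lv})\le R_t+\eps L\qquad\text{where }\tau=L/2s_m .$$
\end{prop}

\begin{proof}
Fix a small $\eta>0$. We shrink the neighbourhood depending on $\eta$, and then
take $t$ large. Constants which may depend on $\eta$ are written $C_\eta$. Put
$\tau_j=L/s_j$ and $A_j=\{|\tau-\tau_j|\le2\}$ for $1\le j\le m$, and
$\tau_0=\infty$.

\smallskip\noindent{\it Step 1: the constraints on $h_t$.}
Near $x_0$ we have $|\kappa^\perp|\le C|z|^{-2}$. By \eqref{eq:delta},
$$\Delta\delta^2\ge t^2W(h_t)-C|z|^{-2}\delta,$$
and $\delta\le CL$ near $A_j$. Integrating against a cut-off function, we find
that the mean of $t^2|z|^2W(h_t)$ over any ball of radius $|z|/10$ centred in
$A_j$ is at most $CL^2$. On $A_j$ the quantity $t|z|$ is comparable to
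$|z|^{-e_j}/L$. Hence $W(h_t)\le L^5|z|^{2e_j}$ outside a set $B_j\subset A_j$
which fills a fraction $O(1/L)$ of each such ball. By Lemma \ref{lem:slice}, at
each point of $A_j\setminus B_j$ there is $a\in H_j$ with
\begin{equation}\label{eq:constraint}
d(h_t,h(a))\le C\log L,\qquad|a\Phi_j|\le C|z|^{e_j}.
\end{equation}

\smallskip\noindent{\it Step 2: the balance at the vertices.}
In the frame $\gamma_j$, the directions in $\BBB$ at $b_j$ are weighted flags
over $\kk$. Let $\xi_\pm$ be the direction of $b_{j\pm1}$, with length
$s_jd(b_j,b_{j\pm1})/|s_j-s_{j\pm1}|$. For $j=m$ let $\xi_+=s_mv$. Put
$y_j=z^{-e_j}\gamma_j\Phi_j\in N_j(\OOO)$.

Let $\nu$ be a cocharacter of $H_j$ over $\kk$ for which the residue of $y_j$
has no component of positive weight. Then $[z^{-\sigma\nu}\gamma_j]\in\CCC_j$
for small $\sigma>0$. The first variation of $J_v$ gives
$$(\xi_+,\nu)+(\xi_-,\nu)\le0,$$
where the pairing of two weighted flags is computed in a torus which splits
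both. This Hilbert--Mumford condition is constructible, so it also holds over
$\CC$ at the general point $x_0$.

Consider on the symmetric space of $H_j$ the sum of $\frac12|y_j(x_0)|^2_h$ and
the Busemann functions with gradients $-\xi_\pm$. This function is convex, and
the condition says that it has nonnegative asymptotic slope along rational
geodesic rays. By approximation in a maximal torus the same holds for all rays.
Its gradient therefore takes arbitrarily small values, since otherwise the
segments from a fixed point to the points of a descending gradient line would
subconverge to a ray of negative slope. We multiply $\gamma_j$ by a constant in
$H_j^\circ$ so that the gradient at the identity is small. Letting
$\xi_\pm\in\plie\cap\hlie_{j-1}$ now denote the Hermitian representatives of the
two flags at $x_0$, we obtain, near $x_0$,
\begin{equation}\label{eq:vertex}
\la\xi_++\xi_-,\xi\ra\le\la\mu(y_j),\xi\ra+\eta|\xi|
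\qquad\text{for all }\xi\in\plie\cap\hlie_j .
\end{equation}
The lengths of $\xi_\pm$ do not depend on $\eta$. The metric $k^v$ has moved by
at most $C_\eta$, which does not affect the statement.

\smallskip\noindent{\it Step 3: an approximate solution.}
For $0\le j<m$ there are commuting $\nu,\nu'\in\plie\cap\hlie_j$, and
$u,u'\in H_j^\circ(\OOO)$ unitary at $x_0$, such that
$$u'\gamma_{j+1}=e^{\nu'}z^{-\nu}u\gamma_j .$$
Indeed, the Cartan decomposition over $\KK$ gives this with $\nu'=0$ and without
unitarity. We then decompose $u(x_0)$ and $u'(x_0)$ by Iwasawa, with respect to
the two opposite parabolic subgroups of $\nu$. Moving a unipotent factor across
$z^{-\nu}$ makes it tend to $1$, and the Levi factors account for $e^{\nu'}$.

On $\tau_{j+1}\le\tau\le\tau_j$ define
$$k_t=h\big(g_j\exp(\theta\nu+\theta\nu'/\tau_{j+1})\,u\gamma_j\big),\qquad
\theta=\frac{L-s_j\tau}{s_{j+1}-s_j},$$
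and on $\tau\le\tau_m$ put $k_t=k^ve^{2Lv}$. For $j=0$ the function $\theta$ is
constant, so $k_t$ extends continuously over $D$ as a metric on $P$. Since
$\theta$ is harmonic, \eqref{eq:split} gives $|\kappa_{k_t}|\le C|z|^{1/q-2}$ on
each piece.

Let $j\ge1$. The component of $u\gamma_j\Phi_j$ of $\nu$-weight $\alpha$ has
order at least $e_j$, because $b_j\in\CCC_j$, and at least $e_{j+1}+\alpha$,
because $b_{j+1}\in\CCC_{j+1}$. As $0\le\theta\le\tau$, it follows that
$$|\Phi_j|_{k_t}\le C_\eta\exp\big(-(\tau-\theta)e_j-\theta e_{j+1}\big)
=C_\eta e^{\tau-L}.$$
For $j=0$ the order is at least $0$, since $\Phi$ is holomorphic, and we get
$|\Phi_0|_{k_t}\le C_\eta e^{\tau_1-L}$. The moment map of $\Phi-\Phi_j$ vanishes
for $k_t$, and $\delta(k_t)\le C_\eta\tau$. So Lemma \ref{lem:W}(2) gives
\begin{equation}\label{eq:feasible}
t^2|z|^2W(k_t)\le C_\eta\,\tau L^{-2}e^{-2\max(\tau-\tau_1,0)}.
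\end{equation}

It remains to join the pieces along the $A_j$. Let $\psi$ be a smooth convex
function, equal to $\max(\cdot,0)$ outside $[-\eta,\eta]$, with $\psi''$ even
and at most $C/\eta$. Put $\chi=\psi''(\tau-\tau_j)$ and
$$Y=\psi(\tau-\tau_j)\xi_-+\psi(\tau_j-\tau)\xi_+ .$$
On $|\tau-\tau_j|\le1$ we replace $k_t$ by $\hat k=h(g_{j-1}e^Y\gamma_j)$. This
metric satisfies \eqref{eq:feasible} on $A_j$, by the same argument applied to
$\Phi_{j-1}$. On $1\le|\tau-\tau_j|\le2$, write $\hat k$ and the adjacent piece
in the frame $\gamma_j$. If the neighbourhood is small and $t$ is large, both
are as close as we wish to the flat metric $h(e^Y)$, together with their first
two derivatives with respect to $|z|\nabla$. We join them there along fibrewise
geodesics, with a cut-off function of $\tau-\tau_j$. Since $W$ is convex,
\eqref{eq:feasible} still holds. The mean curvature of $h(e^Y)$ is
$-|\nabla\tau|^2$ times the covariant acceleration of this curve of metrics.
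Hence on $A_j$, in the frame $\gamma_j$,
\begin{equation}\label{eq:kink}
\kappa_{k_t}=-\chi\,(\xi_++\xi_-)|\nabla\tau|^2
+O\big(\eta\chi+\eta+{\bf1}_{|\tau-\tau_j|\le\eta}\big)|z|^{-2}.
\end{equation}

\smallskip\noindent{\it Step 4: comparison.}
Let $f=\max(d(h_t,k_t),\eta L)$. Consider a point of $A_j\setminus B_j$ at which
$\chi\ne0$ and $f>\eta L$. Write the metric $h(a)$ of \eqref{eq:constraint} as
$h(e^\xi\gamma_j)$ with $\xi\in\plie\cap\hlie_j$. Then $|e^\xi y_j|\le C$, so
$\la\mu(y_j),\xi\ra\le C$ by convexity, and \eqref{eq:vertex} gives
$\la\xi_++\xi_-,\xi\ra\le2\eta|\xi|$. The metric $k_t$ is within $C\eta$ of
$h(\gamma_j)$, and $h_t$ is within $C\log L$ of $h(a)$. So the unit vector at
$k_t$ pointing to $h_t$ is $\xi/|\xi|+O(\eta)$. Thus the first term of
\eqref{eq:kink} contributes at least $-C\eta\chi|z|^{-2}$ to \eqref{eq:dist}.

Together with \eqref{eq:feasible}, this shows that
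$$\Delta f\ge-\Big(C|z|^{1/q}+\epsilon(\tau)+C_\eta\sum_j{\bf1}_{B_j}\Big)|z|^{-2},
\qquad\int\tau\,\epsilon(\tau)\,d\tau\le C\eta L+C_\eta ,$$
for some function $\epsilon\ge0$. The first term has bounded potential. For the
second we may use the potential $C\int\min(\tau,\tau')\epsilon(\tau')d\tau'$,
which is at most $C\eta L+C_\eta$. The Newtonian potential of the third is at
most $C_\eta$. Indeed, points within distance $e^{-\tau_j}$ contribute a bounded
amount, and each of the $O(L)$ larger dyadic scales contributes $O(1/L)$, by the
density bound of Step 1.

We replace $f$ by its maximum over the $q$ sheets. For fixed $t$ it is bounded,
so the differential inequality holds across $D$. Take a polydisc $|z|\le r_0$,
$|w|\le r_1$ centred at $x_0$. On it $f\le R_t+CL$, and where $|z|=r_0$ we have
$f\le R_t+\eta L$ for large $t$. The function $|w|^2+C(r_0^2-|z|^2)$ is
superharmonic if $C$ is large, and the maximum principle gives
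$$f\le R_t+C\eta L+CL\,\big(|w|^2+Cr_0^2\big)/r_1^2 .$$
Take $\eta$ small, then $r_0$ small compared with $r_1$, and restrict to
$|w|<r_0$.
\end{proof}

\subsection{Toral stabilizers}
We prove part (1) of the Main Theorem.

\smallskip\noindent{\it Compactness.}
Let $u_t=\bar h_t-\bar h_1$. This section of $\alie$ is bounded for each fixed
$t$, since $|u_t|\le d(h_t,h_1)$. Pass to the finite connected Galois cover of
$\Xo$ on which $\alie$ is trivial. For a parallel section $\zeta$ the function
$$f_t=\beta_\zeta(h_t,k)+\beta_{-\zeta}(h_1,k)$$
does not depend on the section $k$ of $\MMM$. It is subharmonic by
\eqref{eq:CW} and \eqref{eq:mpos}, because $m_\zeta(k)+m_{-\zeta}(k)=0$. By
Proposition \ref{prop:away}(1) it differs from $\la\zeta,u_t\ra$ by at most
$C\ell$.

Let $M_t$ be the supremum of $f_t$ over the preimage $\tilde\Omega$ of $\Omega$.
Lemma \ref{lem:potential}(1), applied to the maximum over the sheets, gives
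$f_t\le M_t+C\ell$. So $f_t-M_t$ is bounded in $L^1_\loc$. The mean $v_t$ of
$u_t$ over $\tilde\Omega$ lies in $\alie_X$, and $\la\zeta,v_t\ra=M_t+O(1)$.
Letting $\pm\zeta$ run through a basis we obtain
\begin{equation}\label{eq:uniform}
d(h_t,\bar h_1e^{2v_t})\le C\ell .
\end{equation}
Let $\alie_0\subset\alie_X$ consist of the sections which extend holomorphically
to $X$. They generate automorphisms of the pair, so we may assume that
$v_t\perp\alie_0$. Put $h_t'=(e^{-v_t})^*h_t$. By Proposition
\ref{prop:away}(2), every sequence $t\to\infty$ has a subsequence along which
$h_t'$ converges to a solution $h_\infty$ of \eqref{eq:relative}, with
$d(h_\infty,h_1)\le C\ell$. We fix such a subsequence.

Let $v\in\alie_X$ be rational. By \eqref{eq:uniform} and Proposition
\ref{prop:away}(3), Proposition \ref{prop:near} applies with $R_t=|v_t-Lv|$. So
near a general point, for every unit $\zeta\in\BBB_m$,
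\begin{equation}\label{eq:flux}
\beta_\zeta(h_t',k^v)\le|v_t-Lv|-\la\zeta,v_t-Lv\ra+\eps L
\qquad\text{where }\tau=L/2s_m .
\end{equation}
The left hand side is at most $C\tau$ everywhere, and its Laplacian is at least
$-C|z|^{1/q-2}$. Thus Lemma \ref{lem:neck} applies to it.

\smallskip\noindent{\it The vectors $v_t/L$ are bounded.}
If not, we may assume that $|v_t|/L\to\infty$ and that $v_t/|v_t|$ tends to a
unit vector $\zeta\perp\alie_0$. Use \eqref{eq:flux} with the unit vectors in the
direction of $v_t-Lv$, which tend to $\zeta$. By Lemma \ref{lem:neck},
$\la\zeta,h_\infty-k^v\ra$ has slope at most zero. Hence
$$f=\beta_{-\zeta}(h_1,h_\infty)
=\beta_{-\zeta}(h_1,k^v)+\la\zeta,h_\infty-k^v\ra$$
has slope at most $\beta_{-\zeta}(b_D,a_D(v))$, for every rational
$v\in\alie_X$. By Lemma \ref{lem:polygon}(1) and (2), it has slope at most zero
along every $D$. Since $\Delta f=m_{-\zeta}(h_1)\ge0$, Lemma \ref{lem:potential}
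shows that $m_{-\zeta}(h_1)=0$.

So the $h_1$-Hermitian representative of the flag $-\zeta$ is holomorphic and
kills $\Phi$. Its difference with $-\zeta$ is a nilpotent element of the toral
algebra $\hlie$, hence zero. Thus $\zeta$ is $h_1$-Hermitian with constant
eigenvalues. It is bounded, so it extends to $X$. This contradicts
$\zeta\perp\alie_0$.

\smallskip\noindent{\it The weights.}
We may now assume that $v_t/L\to v_\infty$. For rational $v$, \eqref{eq:flux} and
Lemma \ref{lem:neck} show that $|h_\infty-k^v|$ has slope at most
$C|v_\infty-v|$. Near a general point put $k=h(g_me^{\tau a_D(v_\infty)})$.
Letting $v\to v_\infty$, we see that $|h_\infty-k|$ has slope zero. The function
$|h_\infty-k|+C|z|^{1/q}$ is subharmonic by \eqref{eq:bochner}, and so is its
maximum over the sheets. By Lemma \ref{lem:potential}(2) it is bounded. Thus
$h_\infty$ is a limiting configuration with weights $a_D(v_\infty)$, and
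$v_\infty$ solves \eqref{eq:balance} by Lemma \ref{lem:degree}(2).

\smallskip\noindent{\it Uniqueness.}
Let $v$ and $v'$ solve \eqref{eq:balance}. Subtracting the two equations for
$\zeta=v-v'$ gives
$$\sum_D\la a_D(v)-a_D(v'),v-v'\ra\deg D=0 .$$
By Lemma \ref{lem:polygon}(1) we have $a_D(v)=a_D(v')$ for all $D$. So all
subsequential limits have the same weights, and by Lemma \ref{lem:degree}(3) any
two differ by an element of $\alie_X$. For each of them $h_\infty-\bar h_1$ has
mean zero over $\tilde\Omega$. They therefore coincide, and the whole family
$h_t'$ converges.\qed

\subsection{Stability implies convergence}
Now let $H$ be arbitrary. For $k\in\MMM_x$, let $F(h,k)$ be the maximum of
$\beta_\zeta(h,k)$ over the $k$-Hermitian $\zeta\in\hlie_x$ with $|\zeta|\le1$.
This function is $1$-Lipschitz in $h$, and it equals $d(h,k)$ for $h\in\MMM_x$.
So $|F(h,k)-d(\bar h,k)|\le\delta(h)$. The following lemma is a variant of
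Kiselman's minimum principle \cite{Kis}.

\begin{lemma}
The function $\Theta_t(x)=\min_{k\in\MMM_x}\big(F(h_t,k)+F(h_1,k)\big)$ is
subharmonic on $\Xo$.
\end{lemma}

\begin{proof}
Use the local trivialization of \S\ref{ss:stab}. The element
$\pi_\hlie(\kappa_{h(g)}-c)$ commutes with $H$. After solving a Poisson equation
we may therefore assume that $k_0=h(g)$ satisfies \eqref{eq:relative}. Then
$m_\zeta(k_0)=0$ for every constant $\zeta\in\plie\cap\hlie$. For $a\in H^\circ$
and $h$ equal to $h_t$ or $h_1$, put
$$F_p(h;x,a)=\frac1p\log\int_{|\zeta|\le1}
\exp\big(p\,\beta_\zeta((a^{-1})^*h,k_0)\big)\,d\zeta ,$$
where $(a^{-1})^*h$ denotes the pull-back. This function is smooth, and it tends
to $F(h,h(ga))$ locally uniformly as $p\to\infty$. It is plurisubharmonic in $a$
and depends only on $h(a)$, so it is convex on $\MMM_x$. If $a(x)$ is
holomorphic, then the pull-back still solves \eqref{eq:vortex}, so
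$F_p(h;x,a(x))$ is subharmonic by \eqref{eq:CW} and \eqref{eq:mpos}.

The function
$S=F_p(h_t;\cdot)+F_p(h_1;\cdot)+p^{-1}\Tr(h(a)+h(a)^{-1})$ has the same
properties, and it is proper with positive definite Hessian on $\MMM_x$. So its
minimizer depends smoothly on $x$. Given $x_1$, there is a holomorphic $a(x)$
such that $h(a(x))$ agrees with the minimizer to first order at $x_1$. Then
$S(x,a(x))-\min_aS(x,a)=O(|x-x_1|^4)$, and hence $\Delta\min_aS\ge0$ at $x_1$.
Finally let $p\to\infty$. The minima converge locally uniformly, since the
functions are convex and their limit is proper.
\end{proof}

The function $\Theta_t$ differs from $d(h_t,h_1)$ by at most $C\ell$. Put
$R_t=\sup_\Omega\Theta_t$. By Lemma \ref{lem:potential}(1),
\begin{equation}\label{eq:uniform2}
d(h_t,h_1)\le R_t+C\ell,
\end{equation}
and $d(h_t,h_1)-R_t$ is bounded in $L^1_\loc(\Xo)$. So Proposition
\ref{prop:near} applies with $v=0$. In the frame $\gamma_m$, the function
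$F(h_t,k^0)$ is a maximum of functions $\beta_\zeta(h_t,k^0)$ with $\zeta$
constant. Its Laplacian is therefore at least $-C|z|^{1/q-2}$. By Lemma
\ref{lem:neck}, for every $\eps>0$ we have, near a general point,
\begin{equation}\label{eq:slope0}
F(h_t,k^0)\le R_t+\eps\tau+C_\eps\qquad\text{where }\tau\le L/2s_m .
\end{equation}

Assume now that the pair is stable at infinite coupling. We show that $R_t$ is
bounded as $t\to\infty$, by the method of Uhlenbeck--Yau and Simpson. Suppose
that $R_t\to\infty$ along a sequence. Put $k=\bar h_1$, and write
$$h_t=ke^{2R_tu_t},\qquad f_t=d(h_t,k)-R_t .$$
By \eqref{eq:dist}, $\Delta f_t\ge-|\kappa_k-c|$. So along a subsequence $f_t$
converges, in $L^1_\loc$ and almost everywhere, to a quasi-subharmonic function
$f\le C\ell$. The $u_t$ are locally uniformly bounded, $|u_t|\to1$ almost
everywhere, and $f_t^2/R_t\to0$ in $L^1_\loc$. Dividing \eqref{eq:bochner} by
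$R_t$ gives
$$\Delta\big(f_t+f_t^2/2R_t\big)\ge\la\kappa_k-c,u_t\ra
+R_t\la\Psi(R_tu_t)\dbar u_t,\dbar u_t\ra .$$
We integrate this against nonnegative test functions, and apply
\cite[Lemmas 5.4--5.6]{S} and the regularity theorem of \cite{UY}, whose proofs
are local. They give the following. A subsequence of $u_t$ converges, weakly in
$L^2_{1,\loc}$ and almost everywhere, to a section $-\zeta$ with constant
eigenvalues. The eigenspaces of $\zeta$ define a filtration by saturated
subsheaves on $\Xo$, and $\Delta f\ge m_\zeta(k)$. We have $|\zeta|=1$. Also
$\zeta$ lies in $\hlie$ by Proposition \ref{prop:away}(1), and $\zeta\perp\zlie$
by the normalization of $h_t$.

The function $f'=f+\beta_\zeta(h_1,k)$ satisfies $f'\le C\ell$ and
$\Delta f'\ge m_\zeta(h_1)$. By Lemma \ref{lem:degree}(1), $\zeta$ extends to an
$\HHH$-flag on $X$. At almost every point $h_t$ tends to infinity in the
direction $-\zeta$, so $d(h_t,k)-d(h_t,k^0)\to\beta_\zeta(k,k^0)$. Near a
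general point it follows that, almost everywhere,
$$f'=\lim\big(F(h_t,k^0)-R_t\big)+\beta_\zeta(h_1,k^0).$$
By \eqref{eq:slope0}, $f'$ has slope at most $\beta_\zeta(b_D,a_D(0))$. Lemma
\ref{lem:degree}(1) now gives $\lambda_\infty(\zeta;0)\le0$, which contradicts
stability.

So $R_t$ is bounded. By \eqref{eq:uniform2} and Proposition \ref{prop:away}(2),
the $h_t$ subconverge to solutions $h_\infty$ of \eqref{eq:relative} with
$d(h_\infty,h_1)\le C\ell$. By \eqref{eq:slope0}, $d(h_\infty,k^0)$ has slope
zero. As in the toral case it is then bounded near general points, so $h_\infty$
has weights $a_D(0)$. By Lemma \ref{lem:degree}(2) and stability, $h_\infty$ is
irreducible. By Lemma \ref{lem:degree}(3), two limits differ by an element of
$\zlie$, which is zero by the normalization. This proves that (a) implies (c).

\subsection{Existence of a solution implies stability}
Clearly (c) implies (b). Let $k$ be as in (b), and let $\zeta$ be an $\HHH$-flag
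with $\lambda_\infty(\zeta;0)\le0$. By Lemma \ref{lem:degree}(2) we have
$m_\zeta(k)=0$. So $\zeta^k$ is a parallel section of $\hlie$, and it extends
over the singular set of the flag. By irreducibility it lies in $\zlie$. Hence
(b) implies (a), and the Main Theorem is proved.\qed

\section{Examples}\label{sect:examples}

\subsection{Example 1 (Higgs bundles and Vafa--Witten pairs)}
Take $G=\GL(r)$ and $V=\End E\otimes T$, and suppose that the components of
$\Phi$ commute. For $T=\Omega^1_X$, equation \eqref{eq:vortex} is the
Hitchin--Simpson equation. For $T=K_X$ it is the Vafa--Witten equation. If the
$r$ eigenvalues of $\Phi$ are distinct at the general point, then $H$ is a
maximal torus and $Z$ is the discriminant. The space $\alie_X$ has one
coordinate for each irreducible component of the spectral variety.

\begin{corollary}
Let $(E,\Phi)$ be a polystable Higgs bundle or Vafa--Witten pair with
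generically distinct eigenvalues, on a compact Kaehler manifold. As
$t\to\infty$, the metrics of $(E,t\Phi)$ converge up to gauge, smoothly on the
whole complement of the discriminant. The limit is the direct image of a
Hermitian--Einstein metric on the spectral line bundle, with weights determined
by \eqref{eq:J} and \eqref{eq:balance}. If the spectral variety is irreducible
and $\det h_t$ is fixed, then the metrics $h_t$ themselves converge.
\end{corollary}

In particular no bubbling occurs outside the discriminant, and the weights
depend on $\omega$ only through its cohomology class.

\subsection{Example 2 (Rank two)}
Suppose in addition that $r=2$ and that $\Phi$ has eigenvalues $\pm\varphi$ with
$\varphi\in H^0(T)$. Let $L_1,L_2\subset E$ be the saturated eigensheaves, with
$\deg L_1\ge\deg L_2$. Let $n_D$ and $l_D$ be the orders of vanishing along $D$
of $\varphi$ and of $L_1\otimes L_2\to\det E$. The normal form has a single
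step, with $s_1=n_D+1$. Apart from the centre, $\BBB$ is a tree and $\CCC_1$ is
a line at distance $l_D/\sqrt2$ from $b_D$. Minimizing \eqref{eq:J}, we find
that local generators of $L_1$ and $L_2$ have limiting norms comparable to
$|z|^{l_D/2-x_D}$ and $|z|^{l_D/2+x_D}$, where
$$x_D=\min\big((n_D+1)x,\ l_D/2\big).$$
The number $x\ge0$ is the same for all $D$, and \eqref{eq:balance} becomes
$$2\sum_Dx_D\deg D=\deg L_1-\deg L_2 .$$
On a Riemann surface this is the rule found by Mochizuki \cite{Mo}.

\subsection{Example 3 (Real forms and quiver bundles)}
For Higgs bundles of a real reductive group on a Riemann surface, $G$ is the
complexified maximal compact subgroup and $\V$ is the isotropy representation.
A regular semisimple vector has a closed orbit, and $H^\circ$ is a torus if the
real group is complex or quasi-split. For twisted quiver bundles, closed orbits
correspond to semisimple representations, and $H$ is a torus if the simple
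summands are pairwise non-isomorphic. In all these cases part (1) of the Main
Theorem applies. Part (2) applies to all real forms and all multiplicities.

\subsection{Example 4 (Non-abelian spectral data)}
Let $T$ be a line bundle and let $\pi:S\to X$ be a smooth connected spectral
cover in its total space. Let $E=\pi_*F$, with $F$ locally free of rank $p$, and
let $\Phi$ be the tautological field. Assume that the pair is polystable. Here
$H$ is a product of copies of $\GL(p)$, and the $\HHH$-flags are the weighted
filtrations of $F$. Locally $E=\pi_*\OOO_S\otimes\CC^p$. The group $\GL(p,\CC)$
preserves the problem \eqref{eq:J}, so it fixes $a_D(0)$. Hence the weights are
scalar on $F$, and they change the degree of a subsheaf by a fixed multiple of
its rank. The pair is therefore stable at infinite coupling exactly when $F$ is
slope stable with respect to $\pi^*\omega$, and in that case $h_t$ converges.

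\section{Appendix: Moment Map Lemmas}

The first lemma concerns a single point of $\Xo$. Part (3) is a form of the
noncommutative duality inequality of \cite{BF}.

\begin{lemma}\label{lem:W}
There is a constant $C$, depending only on the representation, such that:
\begin{enumerate}
\item if $k\in\MMM_x$, then $|e^\xi\Phi-\Phi|_k^2\le W(ke^{2\xi})$;
\item if $\mu_k(y)=0$, then $W(k)\le C(1+\delta(k))|\Phi-y|^2_k$;
\item $W(h)\le C|\mu_h(\Phi)|$. Consequently, for $A\ge1$, there is a metric
$h'$ with $d(h,h')\le C\log A$ and $W(h')\le W(h)/A$.
\end{enumerate}
\end{lemma}

\begin{proof}
We decompose vectors into eigenvectors of $\xi$. In (1) we have
$W=\sum(e^{2\alpha}-1-2\alpha)|\Phi_\alpha|^2$, and
$e^{2\alpha}-1-2\alpha\ge(e^\alpha-1)^2$.

In (2) write $\bar k=ke^{2\xi}$. Since $\sum\alpha|y_\alpha|^2=0$,
$$-W(k)=\sum\big((e^{2\alpha}-1)|\Phi_\alpha|^2-2\alpha|y_\alpha|^2\big)
\ge-\sum_{\alpha\ne0}\frac{2\alpha(e^{2\alpha}-1)}{e^{2\alpha}-1-2\alpha}
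|\Phi_\alpha-y_\alpha|^2,$$
by completing the square. The fraction is at most $C(1+|\alpha|)$.

In (3) write $\bar h=he^{2\xi}$ and choose a maximal torus, self-adjoint for
$h$, whose Lie algebra contains $\xi$. Let $p_\alpha$ be the squared norms of
the weight components of $\Phi$. Then $|\sum p_\alpha\alpha|\le|\mu_h(\Phi)|$. By
Hoffman's error bound for linear inequalities \cite{Ho}, there are numbers
$0\le q_\alpha\le p_\alpha$ with $\sum q_\alpha\alpha=0$ and
$\sum(p_\alpha-q_\alpha)\le C|\sum p_\alpha\alpha|$. By Jensen's inequality,
$|\Phi|^2_{\bar h}\ge\sum q_\alpha e^{2\alpha(\xi)}\ge\sum q_\alpha$. This is
the first claim. For the second, follow the gradient flow of $W$ at unit speed.
\end{proof}

In the next two lemmas $\Phi$ is in normal form and $x_0$ is a general point. We
put $K_j=K\cap H_j$ and $\plie_j=\plie\cap\hlie_j$.

\begin{lemma}\label{lem:zeros}
After a constant change of trivialization which preserves the groups $H_j$ and
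the normal form, there are smooth functions $g_0=1,g_1,\dots,g_m$, defined near
$x_0$ off $D$, with the following properties. The function $g_j$ takes values in
the centralizer of $H_j$ in $G$, and it tends to $1$ at $x_0$. Moreover
$$\mu_{h(g_j)}(\Phi-\Phi_j)=0,\qquad
|z||\nabla g_j|+|z|^2|\nabla^2g_j|\le C|z|^{1/q}.$$
\end{lemma}

\begin{proof}
Call a function {\it regular} if it is smooth in
$(|z|^{1/q},\arg z^{1/q},w)$ up to $z=0$, and independent of $\arg z^{1/q}$
where $z=0$. Regular functions satisfy the stated derivative bounds. We
construct regular functions $F_i(x,y)$, smooth in $y$ near $0\in N_i$, which are
$K_i$-invariant and have positive definite Levi form in $y$ at $(x_0,0)$. We
begin with $F_0=|y|_x^2$.

Suppose that $F_{i-1}$ is given. It has no linear term, since $N_{i-1}$ has no
invariants. Its constant term and the pluriharmonic part of its quadratic term
are $H_{i-1}$-invariant. We subtract them, which does not affect criticality
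along orbits. Put $n_1=z^{e_1}$ and $n_i=z^{e_i-e_{i-1}}$ for $i>1$. By Taylor's
theorem the function
$$\tilde F(x,y)=|n_i|^{-2}F_{i-1}(x,n_iy)$$
is regular for $y$ in any bounded set, and at $x_0$ it is a $K_{i-1}$-invariant
Hermitian form $|y|^2$.

The vector $\bar\varphi=\varphi_i(x_0)$ has a closed orbit. The minimizer of its
norm nearest to the identity is fixed by $K_i$. So an element of $H_{i-1}$ which
commutes with $H_i$ moves $\bar\varphi$ to a vector of minimal norm. We change
the trivialization by this element, which does not affect the earlier steps. By
the implicit function theorem, for small $y\in N_i$ the function
$$\eta\longmapsto\tilde F\big(x,e^\eta(\varphi_i(x)+y)\big),
\qquad\eta\in\plie_{i-1}\cap\plie_i^\perp,$$
has a unique small critical point $\eta_i(x,y)$. It is regular and
$K_i$-equivariant. Let $F_i(x,y)$ be the critical value. At $x_0$ its quadratic
part is $|y|^2-2|y'|^2$, where $y'$ is the real orthogonal projection of $y$
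onto $\plie_{i-1}\bar\varphi$. The real subspaces $\plie_{i-1}\bar\varphi$ and
$\sqrt{-1}\,\plie_{i-1}\bar\varphi$ are orthogonal, because $\bar\varphi$ is
minimal. So the Levi form of $F_i$ is the squared distance from $y$ to
$\hlie_{i-1}\bar\varphi$, which is positive definite on $N_i$.

Now fix $j$. Put $y_j=0$ and, for $i=j,\dots,1$,
$$\eta_i=\eta_i(x,y_i),\qquad y_{i-1}=n_ie^{\eta_i}(\varphi_i+y_i).$$
All the $y_i$ are fixed by $H_j$, so $g_j=e^{\eta_1}\cdots e^{\eta_j}$ commutes
with $H_j$. Also $g_j(\Phi-\Phi_j)=\varphi_0+y_0$. We claim that $y_i$ is a
critical point of $F_i$ on its $H_i$-orbit. This is trivial for $i=j$. If it
holds for $i$, then $\tilde F(x,e^\eta(\varphi_i+ay_i))$ is critical at
$(\eta,a)=(\eta_i,1)$. The map $(u,\eta,a)\mapsto ue^\eta a$, with
$u\in K_{i-1}$ and $a\in H_i$, is a submersion onto $H_{i-1}$ there. So the
claim holds for $i-1$. For $i=0$ it says that the moment map vanishes.
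\end{proof}

\begin{lemma}\label{lem:slice}
Let $e_j\le e\le e_{j+1}$, where $e_0=-1$ and $e_{m+1}=\infty$, and let $A\ge2$.
Suppose that $W(h)\le A|z|^{2e}$ at a point near $x_0$. Then there is $a\in H_j$
with $d(h,h(a))\le C\log A$ and $|a\Phi_j|\le C|z|^e$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:W}(3) we may assume that $W(h)\le\eps^2|z|^{2e}$, with
$\eps$ small and fixed. By Lemma \ref{lem:W}(1) with $k=h(g_m)$, we have
$h=h(g_ma_0)$ and $|a_0\Phi_0-\Phi_0|\le C\eps|z|^e$.

Let $i\le j$, and suppose that $a_{i-1}\in H_{i-1}$ moves $\Phi_{i-1}$ by at most
$C\eps|z|^e$. Then it moves $\varphi_i+y$ by at most $C\eps|z|^{e-e_i}$, where
$y=z^{-e_i}\Phi_i$ is small. Extend $N_i$ to an $H_i$-invariant complement $N$
of $\hlie_{i-1}\bar\varphi$ in $N_{i-1}$, where $\bar\varphi=\varphi_i(x_0)$. The
map
$$H_{i-1}\times_{H_i}(N_{i-1}^{H_i}\times N)\longrightarrow
N_{i-1}^{H_i}\times N_{i-1},\qquad
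[g,\varphi,y]\longmapsto(\varphi,g(\varphi+y)),$$
is \'etale along the closed orbit of $[1,\bar\varphi,0]$, which it maps
isomorphically onto a closed orbit. By Luna's fundamental lemma \cite{L}, it is
biholomorphic between invariant neighbourhoods of these orbits. Its inverse is
Lipschitz near $(\bar\varphi,\bar\varphi)$. Hence $a_{i-1}=ua_i$, with $u$ close
to $1$, $a_i\in H_i$ and $|a_iy-y|\le C\eps|z|^{e-e_i}$. Thus $a_i$ moves $\Phi_i$
by at most $C\eps|z|^e$. Since $|\Phi_j|\le C|z|^e$, we can take $a=a_j$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:polygon}(3)]
For rational $s>0$, let $\CCC(s)$ be the set of rational points of $\BBB$ whose
model metric, near general points, is within distance $o(\tau)$ of the set
$\{W\le|z|^{2s-2}\}$. This definition does not involve the normal form. We claim
that for $s_j\le s\le s_{j+1}$, with $s_{m+1}=\infty$, a rational point
$b=[\gamma]$ lies in $\CCC(s)$ if and only if
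\begin{equation}\label{eq:Cs}
b\in\BBB_j\quad\text{and}\quad\ord_b\Phi_j\ge s-1 .
\end{equation}
If \eqref{eq:Cs} holds, take $\gamma\in H_j(\KK)$ and apply Lemma \ref{lem:W}(2)
and (3) to $h(g_j\gamma)$. Conversely, let $b\in\CCC(s)$. Lemma \ref{lem:slice}
gives $\ord_b\Phi_j\ge s-1$. It also gives $\ord_by\ge0$ for every constant
vector $y$ fixed by $H_j$, in any representation of $G$. Choose $y$ with closed
orbit and stabilizer $H_j$. Then $\gamma y$ is an $\OOO$-point of $G/H_j$, and
$\gamma\in G(\OOO)H_j(\KK)$ by Hensel's lemma. This proves the claim.

Let $v$ be rational and $S>s_m$. Consider the piecewise geodesic paths $b(s)$
with rational vertices and parameters, such that $b(0)=b_D$ and
$b(s)\in\CCC(s)$ for rational $s$. Condition \eqref{eq:Cs} is jointly convex in
$(s,b)$. So among these paths
$$\frac12\int_0^S|b'(s)|^2ds-\la v,b(S)\ra$$
is minimized exactly by the polygon with vertices $b(s_j)=b_j$, continued with
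velocity $v$. Thus $a_D(v)=b(S)-Sv$ does not depend on the normal form.

A change of coordinates or of trivialization preserves $\KK$, $b_D$ and the sets
$\CCC(s)$. Shrinking the patch enlarges $\kk$, but does not lower the minimum of
$J_v$. Indeed, the relative positions and the constraints of a rational
competitor are constructible conditions on finitely many coefficients, so by the
Nullstellensatz they can be met over the smaller field. This proves (3) for
rational $v$, and the general case follows by continuity.
\end{proof}

\end{document}
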